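\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bc}{\mathbf c}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wid}{\operatorname{width}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\div}{\operatorname{div}}
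\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\d}{\,\mathrm d}

\title[Polynomial bounds on the measure of the free boundary]
{Polynomial bounds on the measure of the free boundary of the lower dimensional obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate the size of the free boundary of the lower dimensional obstacle problem in $\R^{n+1}$ in terms of the frequency $N$ of the solution. For an exponent $\alpha$ depending only on the dimension and on the weight, we show that
\begin{itemize}
\item[(i)] the $(n-1)$-dimensional Minkowski content of the free boundary is at most $CN^\alpha$,
\item[(ii)] the content of the set of points of frequency at least $\lambda$ is at most $C(N/\lambda)^\alpha$,
\item[(iii)] for the fractional Laplacian with a polynomial obstacle of degree $d$, the free boundary has measure at most $Cd^\alpha R^{n-1}$ in any ball of radius $R$.
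\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

The free boundary in the thin obstacle problem is a nonlinear counterpart of the singular set of a harmonic function. It has codimension two, the solution can vanish on it to any finite order, and its complexity is governed by Almgren's frequency. Focardi and Spadaro \cite{FS} proved that its measure is locally finite. Their constant comes from compactness arguments, repeated for each small decrement of the frequency, so it does not say how large the free boundary can be.

Here we prove that the measure grows at most like a power of the frequency. Elementary examples show that it can grow linearly. Thus the maximal size of the free boundary is determined up to the value of the exponent.

\subsection{The problem}
Let $n\ge2$, $a\in(-1,1)$ and $s:=(1-a)/2$. We write $X=(x,y)\in\R^n\times\R$ and identify $\R^n$ with $\{y=0\}$. Balls of $\R^{n+1}$, their upper halves and balls of $\R^n$ are denoted by $B_r(x)$, $B_r^+(x)$ and $B'_r(x)$. A \emph{solution} in $B_R$ is a function $u\in H^1(B_R,|y|^a\d X)$, even in $y$, such that
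\begin{equation}\label{e:pb}
\begin{cases}
u\ge0 &\text{on }B_R',\\
\div(|y|^a\nabla u)\le0 &\text{in }B_R,\\
\div(|y|^a\nabla u)=0 &\text{in }B_R\setminus\Lambda(u),
\end{cases}
\qquad \Lambda(u):=\{x\in B_R':u(x,0)=0\}.
\end{equation}
The case $a=0$ is the Signorini problem. The \emph{free boundary} $\Gamma(u)$ is the boundary of $\Lambda(u)$ in $B_R'$. The Cauchy data of $u$ are
\[
f:=u(\cdot,0),\qquad g:=-c_s\lim_{y\downarrow0}y^a\de_yu(\cdot,y),
\]
where $c_s>0$ is the constant for which $g=(-\Delta)^sf$ in the extension of Caffarelli and Silvestre \cite{CS}. The free boundary is contained in the \emph{nodal set} $\cN(u):=\{f=g=0\}$. For $u\not\equiv0$ and $x\in\R^n$, the \emph{frequency} is
\[
I(x,r):=\frac{r\int_{B_r(x)}|\nabla u|^2|y|^a}{\int_{\de B_r(x)}u^2|y|^a}.
\]
It is nondecreasing in $r$, and $I(x,0^+)$ is the order of vanishing of $u$ at $x$.

\subsection{A short account of earlier work}
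We recall three groups of results.

\smallskip
\noindent{\bf A. Regularity and blow-ups.}
The optimal regularity of $u$, and the regularity of $\Gamma(u)$ near the points of frequency $1+s$, are proved in \cite{AC,ACS,CSS}. For $a=0$, points of even frequency are studied in \cite{GP}. Franceschini and Savin \cite{FrSa} showed that no frequency lies in $(2k,2k+1)$ and that frequencies other than the planar ones do occur. Fern\'andez-Real \cite{FR} constructed a free boundary point of odd frequency. No classification of the blow-ups is available.

\smallskip
\noindent{\bf B. Measure and structure of the free boundary.}
By \cite{FS}, the set $\Gamma(u)$ is $(n-1)$-rectifiable and has locally finite Minkowski content. See \cite{KW} for the related rectifiability theorem for two-valued harmonic functions. For $a=0$, Franceschini and Serra \cite{FrSe} cover $\Gamma(u)$ by countably many $C^{1,1}$ manifolds, up to a set of dimension $n-2$. To our knowledge, no explicit dependence of $\cH^{n-1}(\Gamma(u))$ on the frequency has been obtained for $n\geq2$.

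\smallskip
\noindent{\bf C. Linear equations.}
The nodal set of a harmonic function of frequency $N$ has measure at most $CN$ \cite{DF,Lin}. For smooth coefficients, Logunov \cite{Lo} replaced the bound $N^{CN}$ of Hardt and Simon \cite{HS} by $CN^\alpha$, and according to \cite{OAI} one cannot always take $\alpha=1$. In codimension two, Naber and Valtorta \cite{NV2} proved the bound $C^{N^2}$ for critical sets. Nearly sharp and sharp bounds for harmonic functions appeared very recently \cite{SZ,Sharp}. Solutions of \eqref{e:pb} are in general not even $C^2$ along the set to be measured, and these results do not apply to them.

\subsection{The main results}
Let $\cT_r(E)$ be the $r$-neighborhood of a set $E$ in $\R^{n+1}$.

\begin{theorem}\label{t:main}
There are constants $C$ and $\alpha$, depending only on $n$ and $s$, with the following property. Let $u\not\equiv0$ solve \eqref{e:pb} in $B_1$ and let $N:=1+I(0,1)$. Then
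\[
\cL^{n+1}\big(\cT_r(\cN(u)\cap B_{1/2})\big)\le C\,N^\alpha r^2\qquad\forall\,r\in(0,1).
\]
In particular, $\cH^{n-1}(\Gamma(u)\cap B_{1/2})\le CN^\alpha$.
\end{theorem}

For the points where $u$ vanishes to high order, only the ratio of the two frequencies matters. Set $\cN_\lambda(u):=\{x\in\cN(u):I(x,0^+)\ge\lambda\}$.

\begin{theorem}\label{t:mult}
In the setting of Theorem~\ref{t:main}, for every $\lambda\ge1$,
\[
\cL^{n+1}\big(\cT_r(\cN_\lambda(u)\cap B_{1/2})\big)\le C\,(N/\lambda)^\alpha r^2\qquad\forall\,r\in(0,1).
\]
\end{theorem}

For instance, the measure of the set of points of frequency at least $N/2$ is bounded independently of $u$. For global problems the frequency can be eliminated from the statement.

\begin{corollary}\label{c:poly}
Let $\varphi$ be a polynomial of degree $d\ge1$ on $\R^n$. Let $v$ be a bounded solution of $\min\{(-\Delta)^sv,\,v-\varphi\}=0$, understood through its extension to $\R^{n+1}$. Then
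\[
\cH^{n-1}\big(\de\{v=\varphi\}\cap B'_R(x)\big)\le C\,d^\alpha R^{n-1}\qquad\forall\,x\in\R^n,\ R>0,
\]
with $C$ and $\alpha$ depending only on $n$ and $s$.
\end{corollary}

\subsection{Comments on the main results}

\subsubsection{The exponent}
Every polynomial $\varphi(x)$ has the even extension
\begin{equation}\label{e:ext}
\tilde\varphi(x,y):=\sum_{k\ge0}\frac{(-1)^ky^{2k}\Delta^k\varphi(x)}{4^kk!\,(1-s)_k},\qquad \div(|y|^a\nabla\tilde\varphi)=0,
\end{equation}
where $(\cdot)_k$ is the Pochhammer symbol. Take for $\varphi$ the square of the Chebyshev polynomial of degree $d$ in $x_1$. Then $\tilde\varphi$ solves \eqref{e:pb}, its frequency is at most $2d$, and for large $d$ its free boundary has measure at least $cd$ in $B_{1/2}$. Hence $\alpha\ge1$. Our exponent is not explicit, and we do not decide whether $\alpha=1$ is admissible.

\subsubsection{Scope}
The proof does not use the finiteness theorem of \cite{FS}, nor any classification of homogeneous solutions. It covers the nodal points in the interior of $\Lambda(u)$. Analytic obstacles reduce locally to the zero obstacle by subtracting \eqref{e:ext}.

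\subsection{Concerning the proofs}
The scheme of \cite{FS}, which builds on \cite{NV1,DMSV}, controls the square of the flatness of $\Gamma(u)$ by increments of $I$, with constants depending on $N$. To get a power of $N$ we control it by increments of $\log I$, and of a companion quantity, with constants independent of $N$. This takes three ingredients.

The first is a holomorphic function. Integrate $f$ and $g$, with suitable weights, over the balls tangent to a given hyperplane at a nodal point. A complex combination of the two integrals is the boundary value of a holomorphic function of the signed diameter, and the inequalities $f,g\ge0$ confine its argument to a sector. Jensen's formula then shows that the Cauchy data have comparable mass in opposite directions, up to an error governed by the zeros of this function. Related uses of these signs are the unique continuation theorem of Baouendi and Rothschild \cite{BR} and the frequency gaps of \cite{FrSa}.

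The second is the flatness estimate. When the frequency changes by at least a fixed amount, we combine the symmetry just described with a comparison of balls in the spirit of the simplex lemma of \cite{Lo}. When it changes less, we subtract the approximate Euler identities at nearby points, as in \cite{DMSV,FS}, and use a Gaussian weight to obtain the correct dependence on the frequency.

The third is a rigidity statement. Flatness alone allows an almost flat sheet of high frequency to be accompanied by a parallel sheet at every dyadic distance. We show that such sheets must lose a power of their frequency, unless they lie over a hole of the main sheet. The holes are counted by means of the discrete Reifenberg theorem of Naber and Valtorta \cite{NV1} and a regularized stopping time of the kind used by David and Semmes \cite{DS}.

\subsection{Structure of the paper}
The preliminaries are in \S~\ref{s:prelim}. The three ingredients occupy \S~\ref{s:holo}, \S~\ref{s:flat} and \S~\ref{s:rigid}. The covering argument and the proofs of the main results are in \S~\ref{s:measure}.

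The letters $C,c$ denote positive constants depending only on $n$ and $s$, unless otherwise indicated. We write $\approx$ for equality up to such constants, and we set $r_j:=2^{-j}$.

\section{Preliminaries on the thin obstacle problem}\label{s:prelim}

\subsection{Regularity and frequency}
We use the following estimate from \cite{CSS}; see also \cite[Theorem~2.1]{FS}.

\begin{theorem}\label{t:reg}
There is $\gamma=\gamma(s)\in(0,s)$ such that every solution in $B_1$ satisfies
\[
\|u\|_{C^\gamma(B^+_{1/2})}+\|\nabla_xu\|_{C^s(B^+_{1/2})}+\|y^a\de_yu\|_{C^\gamma(B^+_{1/2})}\le C\|u\|_{L^2(B_1,|y|^a)}.
\]
Moreover, $f\ge0$, $g\ge0$ and $fg=0$. Consequently $g\nabla f=0$.
\end{theorem}

Let $h(x,r)^2:=r^{-n-a}\int_{\de B_r(x)}u^2|y|^a$. Almgren's identities (cf.~\cite{CSS}) state that $r\de_r\log h=I$ and that, for every $\kappa\in\R$,
\begin{equation}\label{e:alm}
\int_{\de B_r(x)}\big((X-x)\cdot\nabla u-\kappa u\big)^2|y|^a=\Big(\frac r2\,\de_rI+(I-\kappa)^2\Big)\int_{\de B_r(x)}u^2|y|^a.
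\end{equation}
If $x\in\cN(u)$, then $I(x,\cdot)\ge\gamma$ by H\"older continuity. We use this freely to absorb additive constants. Also $\nabla f(x)=0$, so that for $|w-x|\le r$
\begin{equation}\label{e:vanish}
f(w)\le Ch(x,2r)\Big(\frac{|w-x|}r\Big)^{1+s},\qquad r^{2s}g(w)\le Ch(x,2r)\Big(\frac{|w-x|}r\Big)^{\gamma}.
\end{equation}

\begin{lemma}\label{l:near}
If $u$ is a solution in $B_{10r}(x)$ and $|x-x'|\le r$, then $I(x',r)\le C(1+I(x,10r))$. If $u$ is a solution in $B_1$, then $I(x,1/16)\le C(1+I(0,1))$ for all $x\in B'_{1/2}$.
\end{lemma}

\begin{proof}
Since $h$ is nondecreasing, the weighted mean of $u^2$ on $B_r(x)$ lies between $c\,h(x,r/2)^2$ and $Ch(x,r)^2$. Hence $h(x',4r)\le Ch(x,10r)$ and $h(x,r/2)\le Ch(x',2r)$. This gives $2^{I(x',2r)}\le C\,20^{I(x,10r)}$, which is the first claim.

For the second, normalize $h(0,1)=1$, so that $h(x,1/8)\le C$ on $B'_{1/2}$. If $h(x,1/32)\ge e^{-D}$ with $D\geq0$, then $I(x,1/16)\le C(1+D)$. Therefore $h(x',1/32)\ge c\,h(x,1/128)\ge e^{-C(1+D)}$ for $|x'-x|\le1/64$. We iterate this a bounded number of times, starting from the origin.
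\end{proof}

\subsection{The Cauchy data}

\begin{lemma}\label{l:cauchy}
Fix $\chi\in C_c^\infty(B_2';[0,1])$ with $\chi=1$ on $B_1'$. Let $u$ be a solution in $B_4$ with $\|u\|_{L^2(B_4,|y|^a)}\le1$. Then:
\begin{itemize}
\item[(i)] the function $q:=(-\Delta)^s(\chi f)-g$ extends holomorphically to the ball of radius $c$ in $\mathbb C^n$, and $|q|\le C$ there;
\item[(ii)] $\sup_{B_c}|u|\le C\big(\int_{B_3'}(f+g)\big)^{c}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U$ be the extension of $\chi f$ and let $v:=u-U$ in $B_1^+$. The odd reflection of $v$ solves $\div(|y|^a\nabla v)=0$ in $B_1$, and so do its tangential derivatives. Iterating the Caccioppoli inequality and using the local boundedness estimate of \cite{FKS}, we get $|\de_x^\beta v|\le C^{|\beta|+1}|\beta|!$ in $B^+_{1/2}$. The equation gives
\[
y^a\de_yv(x,y)=\frac{q(x)}{c_s}-\int_0^yt^a\Delta_xv(x,t)\d t.
\]
Taking $y=1/4$, we see that $q$ satisfies the same bounds on $B'_{1/4}$. This proves (i). Since $v(x,0)=0$, iteration of the identity yields, near the origin,
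\[
v(x,y)=\frac{y^{2s}}{2s\,c_s}\sum_{k\ge0}\frac{(-1)^ky^{2k}\Delta^kq(x)}{4^kk!\,(1+s)_k}.
\]

Let $\eps:=\int_{B_3'}(f+g)$ and fix $\beta\in(2s,1+s)$, $\beta\neq1$. Interpolation with Theorem~\ref{t:reg} bounds $\|\chi f\|_{C^\beta}$ and $\sup_{B_1'}g$ by $C\eps^c$. Thus $|U|\le C\eps^c$, and $|q|\le C\eps^c$ on $B'_1$. The two constants theorem, applied in each variable, gives $|q|\le C\eps^c$ on a smaller complex ball, with a smaller exponent. The series then proves (ii).
\end{proof}

Set $\bar m(x,r):=r^{-n}\int_{B'_r(x)}(f+r^{2s}g)$. Rescaling (ii) gives $h(x,cr)\le C\,\bar m(x,r)^c\,h(x,2r)^{1-c}$. Together with \eqref{e:vanish}, this shows that
\begin{equation}\label{e:mbar}
\big|\log\bar m(x,r)-\log h(x,r)\big|\le C\,I(x,2r)\qquad\forall\,x\in\cN(u).
\end{equation}

\subsection{Standing assumptions}
Let $R_0\ge400$ be the constant fixed in Proposition~\ref{p:holo} below. Until \S~\ref{ss:end}, $u\not\equiv0$ is a solution in $B_{R_0+1}$, $\gamma\le\lambda\le N$, and
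\begin{equation}\label{e:stand}
E\subset\cN_\lambda(u)\cap B'_{1/2},\qquad I(x,R_0)\le N\quad\forall\,x\in E.
\end{equation}

\section{A holomorphic function attached to the Cauchy data}\label{s:holo}

\subsection{Integrals over tangent balls}
For $x\in E$ and $e\in\Sp$ set $p_e(w):=(w-x)\cdot e/|w-x|^2$. The set $\{p_e>1/r\}$ is the ball with diameter $[x,x+re]$. In this section $\Gamma(\cdot)$ is Euler's function. Define
\[
\Phi_e(r):=\int_{\{p_e>1/r\}}\frac{f(w)\d w}{|w-x|^{n+2s}},\qquad
\Psi_e(r):=\frac1{\Gamma(1+2s)}\int\Big(p_e(w)-\frac1r\Big)_+^{2s}\frac{g(w)\d w}{|w-x|^{n-2s}}.
\]
Both integrals converge by \eqref{e:vanish}, and both are nondecreasing in $r$. For a Borel set $S\subset\Sp$ let
\[
m_S(x,r):=\int_S\big(\Phi_e(r)+\Psi_e(r)\big)\d e,\qquad m:=m_{\Sp}.
\]
Writing $\theta=(w-x)/|w-x|$ and $t_+^0=\mathbf 1_{\{t>0\}}$, we have
\begin{equation}\label{e:kernel}
m_S(x,r)=\int\Big(\frac{f\,k_{0}}{|w-x|^{n+2s}}+\frac{g\,k_{2s}}{\Gamma(1+2s)|w-x|^n}\Big)\d w,\qquad k_{b}:=\int_S\Big(e\cdot\theta-\frac{|w-x|}r\Big)_+^b\d e.
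\end{equation}
For $S=\Sp$ one has $k_b\approx(1-|w-x|/r)_+^{b+(n-1)/2}$. Hence $c\,\bar m(x,r/2)\le r^{2s}m(x,r)\le Ch(x,2r)$, and by \eqref{e:mbar}
\begin{equation}\label{e:mh}
\big|\log\big(r^{2s}m(x,r)\big)-\log h(x,r)\big|\le C\,I(x,2r).
\end{equation}
We denote by $\D_R$ the disc of radius $R$ in $\mathbb C$ and by $\D_R^+$ its upper half.

\begin{proposition}\label{p:holo}
If $R_0=R_0(n,s)$ is large, then for all $x\in E$ and $e\in\Sp$ there is a function $F_e$, holomorphic in $\D^+_{100}$ and continuous on the closure, such that
\begin{equation}\label{e:bv}
F_e(r)=\Psi_e(r)-e^{i\pi s}\Phi_e(r)\quad\text{for }r>0,\qquad F_e(-\bar\zeta)=\overline{F_{-e}(\zeta)}.
\end{equation}
It depends continuously on $e$, and $|F_e|\le C\rho^{-2s}h(x,R_0\rho)$ in $\D^+_{100\rho}$ for every $\rho\le1$.
\end{proposition}

\begin{proof}
It suffices to construct $F_e$ on a fixed half-disc $\D^+_{c}$, with $|F_e|\le C$, when $x=0$ and $u$ is as in Lemma~\ref{l:cauchy}. The statement then follows by scaling, with $R_0=400/c$, because the boundary values on a segment determine $F_e$.

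\smallskip
\noindent{\bf 1.} Let $\bar g:=(-\Delta)^s(\chi f)$, and consider the Kelvin transforms
\[
f^*(\xi):=|\xi|^{2s-n}(\chi f)(\xi/|\xi|^2),\qquad g^*(\xi):=|\xi|^{-2s-n}\,\bar g(\xi/|\xi|^2).
\]
They satisfy $(-\Delta)^sf^*=g^*$; see \cite[Proposition~A.1]{RS}. Here $f^*$ is of class $C^{1,s}$, $|f^*|\le C(1+|\xi|)^{s-1-n}$ and $|g^*|\le C(1+|\xi|)^{-n-2s}$. Let $\phi(p)$ and $\psi(p)$ be the integrals of $f^*$ and $g^*$ over $\{\xi\cdot e=p\}$. Then
\[
0\le\phi\le C(1+|p|)^{s-2},\qquad|\psi|\le C(1+|p|)^{-1-2s},\qquad\hat\psi(\tau)=|\tau|^{2s}\hat\phi(\tau).
\]
Define $J\psi(p):=\Gamma(2s)^{-1}\int_0^\infty t^{2s-1}\psi(p+t)\d t$. If we insert a factor $e^{-\eps t}$ in this integral, its Fourier transform becomes $(\eps-i\tau)^{-2s}|\tau|^{2s}\hat\phi$. As $\eps\downarrow0$ this converges in $L^2$ to $e^{i\pi s\operatorname{sign}\tau}\hat\phi$. Therefore
\begin{equation}\label{e:hilbert}
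J\psi(p)=\cos(\pi s)\,\phi(p)-\frac{\sin(\pi s)}\pi\,\mathrm{p.v.}\!\int\frac{\phi(t)}{p-t}\d t\qquad\text{for a.e. }p.
\end{equation}

\noindent{\bf 2.} For $p\ge C$, the value $J\psi(p)$ only involves $\bar g=g+q$ near the origin. Changing variables back, the contribution of $g$ is $-\frac{\mathrm d}{\mathrm dp}\Psi_e(1/p)$, and $\phi(p)=-\frac{\mathrm d}{\mathrm dp}\Phi_e(1/p)$.

Expand $q=\sum_kq_k$ in homogeneous polynomials. The term $q_k$ contributes to $\psi$ the amount
\[
p^{-1-2s-k}\int_{\{\xi\cdot e=1\}}q_k(\xi)\,|\xi|^{-n-2s-2k}.
\]
So it contributes to $J\psi$ a term $d_k(e)p^{-1-k}$, where $|d_k(e)|\le C^{k+1}$ and $d_k(-e)=(-1)^kd_k(e)$. We integrate \eqref{e:hilbert} and set $r=1/p$:
\[
\Psi_e(r)-\cos(\pi s)\Phi_e(r)=\frac{\sin(\pi s)}\pi\int\log|1-rt|\,\phi(t)\d t-\sum_{k\ge1}\frac{d_k(e)}kr^k+c'\log r+c''.
\]
All terms but the last two vanish as $r\downarrow0$, so $c'=c''=0$. Define, with the principal logarithm,
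\[
F_e(\zeta):=\frac{\sin(\pi s)}\pi\int\log(1-\zeta t)\,\phi(t)\d t-\sum_{k\ge1}\frac{d_k(e)}k\zeta^k.
\]
On the positive axis its imaginary part is $-\sin(\pi s)\Phi_e(r)$, and its real part has just been computed. Replacing $e$ by $-e$ replaces $\phi(t)$ by $\phi(-t)$, which gives the symmetry in \eqref{e:bv}. Boundedness and continuity follow from the bounds on $\phi$ and $d_k$.
\end{proof}

Set $F_S:=\int_SF_e\d e$ and $F:=F_{\Sp}$. Because $f,g\ge0$, the values $F_S(r)$ for $r>0$ lie in the sector $-\pi(1-s)\le\arg\le0$, and
\begin{equation}\label{e:sector}
|F_S(r)|\approx m_S(x,r),\qquad|F_S(-r)|\approx m_{-S}(x,r).
\end{equation}

\subsection{Zeros and antipodal symmetry}

\begin{proposition}\label{p:zeros}
For each $x\in E$ there is a finite list of numbers $t_k\in(0,1]$ such that
\begin{equation}\label{e:count}
\#\{k:t_k\le\rho\}\le C\,I(x,R_0\rho)\qquad\forall\,\rho\le1,
\end{equation}
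and such that the following holds with $Z(x,\rho):=\sum_k\min\{\rho/t_k,\,t_k/\rho\}$. Let $A\ge2$ and $A\rho\le1$.
\begin{itemize}
\item[(i)] There is an affine function $l$ with $\int_{\rho/A}^{A\rho}|\log m(x,r)-l(\log r)|\,\frac{\mathrm dr}r\le C_A(1+Z(x,\rho))$.
\item[(ii)] If $S\cup(-S)=\Sp$, then $\int_{\rho/A}^{A\rho}\log\frac{m(x,r)}{m_S(x,r)}\,\frac{\mathrm dr}r\le C_A(1+Z(x,\rho))$.
\end{itemize}
\end{proposition}

\begin{proof}
\noindent{\bf 1.} By \eqref{e:mh} and \eqref{e:sector}, $F$ has no real zeros other than $0$, and $|\arg F|\le\pi(1-s)$ on the real axis. Let $\Omega$ be holomorphic in the upper half-plane, with $\Im\Omega$ equal to the Poisson integral of $\mathbf 1_{(-100,100)}\arg F$. Since $\Im\Omega$ is bounded, $|\Omega'(\zeta)|\le C/\Im\zeta$. The $L^2$ bound for conjugate functions gives
\begin{equation}\label{e:bmo}
\int_{\rho/A}^{A\rho}|\Omega(r)-\Omega(i\rho)|\,\frac{\mathrm dr}r\le C_A.
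\end{equation}

The argument of $G:=Fe^{-\Omega}$ tends to $0$ at the real points other than $0$. By reflection of $\log G$, the function $G$ extends holomorphically to $\D_{100}\setminus\{0\}$. Near the origin, $\log|G|\le\mathrm{const}+C\log(1/|\Im\zeta|)$. The mean value inequality on discs of radius $|\zeta|/2$ allows us to replace $|\Im\zeta|$ by $|\zeta|$. So $G$ has at most a pole of order $k_0\le C$. Replacing $\Omega$ by $\Omega-k_0\log\zeta$ preserves the bounds on $\Omega$ and makes $G$ holomorphic in $\D_{100}$.

For $\rho\le1$, the same mean value argument on $|\zeta|=50\rho$ gives
\[
\sup_{\D_{50\rho}}|G|\le C\rho^{-2s}h(x,R_0\rho)\,|e^{-\Omega(i\rho)}|.
\]
By \eqref{e:mh} and \eqref{e:bmo}, the right-hand side is at most $e^{CI(x,R_0\rho)}|G(r)|$ for some $r\in[\rho/2,\rho]$. By Jensen's formula, $G$ has at most $CI(x,R_0\rho)$ zeros in $\D_{10\rho}$.

Let $\zeta_k$ be the zeros in $\D_{10}$, with multiplicity, and let $N_x:=I(x,R_0)$. Write $G=e^\Theta\prod_k(\zeta-\zeta_k)$ in $\D_{10}$. The bounds for $\rho=1$, the maximum principle in $\D_{50}$ and Harnack's inequality give
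\begin{equation}\label{e:Theta}
|\Theta'|\le CN_x\quad\text{in }\D_5,\qquad\Re\big(\Omega(i)+\Theta(0)\big)\ge\log h(x,R_0)-CN_x.
\end{equation}
Our list consists of the numbers $\min\{|\zeta_k|,1\}$ with $\zeta_k\ne0$, together with $\lceil N_x\rceil$ copies of $1$. Then \eqref{e:count} holds, and $Z(x,\rho)\ge N_x\rho$.

\smallskip
\noindent{\bf 2.} We have
\[
\log m(x,r)=\Re\Omega(r)+\Re\Theta(r)+\sum_k\log|r-\zeta_k|+O(1).
\]
In $L^1([\rho/A,A\rho],\mathrm dr/r)$, the function $\log|r-\zeta_k|$ is within $C_A|\zeta_k|/\rho$ of $\log r$ if $|\zeta_k|\le\rho$. Otherwise it is within $C_A\rho/|\zeta_k|$ of a constant. With \eqref{e:bmo} and \eqref{e:Theta}, this proves (i).

\smallskip
\noindent{\bf 3.} For (ii) we may shrink $S$ so that $S\cap(-S)=\emptyset$. On the imaginary axis we then have $F=2\Re F_S$, so that $|F_S|\ge|F|/2$.

Let $\zeta_k^*$ be the one among $\zeta_k,\bar\zeta_k$ in the closed lower half-plane, and set $\tilde F:=e^{\Omega+\Theta}\prod_k(\zeta-\zeta_k^*)$. Then $|\tilde F|=|F|$ on the real axis. Averaging each factor over $\rho'\in[\rho,2\rho]$, we find $\rho'$ with $\log|\tilde F/F|(i\rho')\le CZ(x,\rho)$.

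In $\D_2^+$ the function $\log|\tilde F|$ is the Poisson integral of its boundary values, and $F_S$ is bounded. If $\omega$ is the harmonic measure of $\D_2^+$ at $i\rho'$, it follows that
\[
-C-CZ(x,\rho)\le\log|F_S/\tilde F|(i\rho')\le\int\log|F_S/\tilde F|\d\omega.
\]
On the arc, $\omega$ has density at most $C\rho$, and $\log^+|F_S/\tilde F|$ has integral at most $CN_x$ by \eqref{e:Theta}. So the arc contributes at most $CZ(x,\rho)$. On the diameter the integrand is at most $C$. On $[\rho/A,A\rho]$ it is at most $C-\log(m/m_S)$, and there $\omega$ has density at least $c_A/\rho$. This proves (ii).
\end{proof}

\subsection{The relative pinching}
We now fix a large constant $A=A(n,s)\ge R_0$. It has to exceed certain constants which come from Lemma~\ref{l:near} and \eqref{e:mh}, and which do not depend on $A$. This is used in \eqref{e:growth} and in step 2 of Lemma~\ref{l:small}. For $x\in E$ and $j\ge0$ set
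\[
\delta_j(x):=\min\Big\{1,\frac{Z(x,r_j)}{I(x,R_0r_j)}\Big\}+\log\frac{I(x,Ar_j)}{I(x,r_j/A)}\quad\text{if }Ar_j\le1,\qquad\delta_j(x):=1\quad\text{otherwise.}
\]

\begin{lemma}\label{l:sum}
For every $x\in E$ we have $\sum_j\delta_j(x)\le C(1+\log(N/\lambda))$.
\end{lemma}

\begin{proof}
The logarithmic terms have bounded overlap, and $\lambda\le I\le N$. For the other terms, let $K(\rho):=\lambda+\sum_k\rho/(\rho+t_k)$. Then $K(r_j)-K(r_{j+1})\ge Z(x,r_j)/6$. By \eqref{e:count}, $K(\rho)\le CI(x,R_0\rho)+Z(x,\rho)$. Hence
\[
\min\Big\{1,\frac{Z(x,r_j)}{I(x,R_0r_j)}\Big\}\le C\,\frac{Z(x,r_j)}{K(r_j)}\le C\log\frac{K(r_j)}{K(r_{j+1})}.
\]
The sum telescopes, and $\lambda\le K\le CN$.
\end{proof}

Suppose that $\delta_j(x)\le1/2$, and let $\kappa:=I(x,r_j)$. Then $Z(x,r_j)\le2\kappa\,\delta_j(x)$. For $A$ large, \eqref{e:mh} gives
\begin{equation}\label{e:growth}
\Big(\frac\kappa2-2\Big)\log\frac A4\le\log\frac{m(x,Ar/4)}{m(x,r)}\le3\kappa\log\frac A4\qquad\forall\,r\in[r_j,2r_j].
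\end{equation}
If also $\delta_j(x')\le1/2$ and $|x-x'|\le r_j$, then $I(x',r_j)\approx\kappa$ by Lemma~\ref{l:near}, with constants independent of $A$.

\section{Flatness and frequency function}\label{s:flat}

The \emph{width} of a bounded set $S\subset\R^n$ is $\inf_{|e|=1}\sup_{x,x'\in S}e\cdot(x-x')$. The aim of this section is the following estimate, whose constants do not depend on the frequency.

\begin{proposition}\label{p:flat}
There is a function $P:E\times(0,1]\to[0,\,C(1+\log(N/\lambda))]$, nondecreasing and right continuous in the radius, such that for $r'<r$
\begin{equation}\label{e:P0}
P(x,r)-P(x,r')\ge\log\frac{I(x,r)}{I(x,r')}+\sum_{r'<r_j\le r}\delta_j(x),
\end{equation}
and such that every finite set $S\subset E$ with $\diam S\le r_j$ satisfies
\begin{equation}\label{e:P1}
\wid(S)^2\le C\,r_j^2\,\max_{x\in S}\big(P(x,r_j)-P(x,r_{j+1})\big).
\end{equation}
\end{proposition}

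\subsection{Comparison of tangent balls}
Given points $x_0,\dots,x_k\in E$ with $k\le n$, we write $\fm(r):=\max_im(x_i,r)$.

\begin{lemma}\label{l:balls}
Let $\diam\{x_i\}\le d$, $0<\ell\le d$ and $16d^2/\ell\le r\le1$. For each $i$ set
\[
S_i:=\{e\in\Sp:\ e\cdot(x_{i'}-x_i)\ge\ell\ \text{for some }i'\}.
\]
Then $m_{S_i}(x_i,r)\le C\,\fm(r-\ell/4)$.
\end{lemma}

\begin{proof}
Assume $x_i=0$ and let $r':=r-\ell/4$. We compare the kernels in \eqref{e:kernel} at a point $w=|w|\theta$ where the kernel of $m_{S_i}(0,r)$ does not vanish.

If $1-|w|/r\ge\ell^2/(8d^2)$, then $r-|w|\ge2\ell$, so $r'-|w|\ge\frac78(r-|w|)$. In this case the kernel is at most a constant times that of $m(0,r')$.

Otherwise $|w|\ge r/2$, and some $e\in S_i$ has $e\cdot\theta>|w|/r$. This implies $|e-\theta|\le\ell/(2d)$. Hence $\theta\cdot x_{i'}\ge\ell/2$ for some $i'$, and
\[
|w-x_{i'}|\le|w|-\ell/2+d^2/r\le|w|-\ell/4.
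\]
In this case the kernel is at most a constant times that of $m(x_{i'},r')$.
\end{proof}

In the next two lemmas, $x_0,\dots,x_n\in E$ satisfy $\diam\{x_i\}\le d$, and
\[
\rho=r_k\ge d,\qquad\delta:=\max_i\delta_k(x_i),\qquad\kappa:=I(x_0,\rho).
\]

\begin{lemma}\label{l:large}
We have $\wid\{x_i\}\le C\rho\,(\delta+1/\kappa)+Cd^2/\rho$.
\end{lemma}

\begin{proof}
Let $2\ell$ be the width. We may assume that $\delta\le1/2$ and $\ell\ge16d^2/\rho$. The sets of Lemma~\ref{l:balls} satisfy $S_i\cup(-S_i)=\Sp$. Put $\cD(r):=\sum_i\log\big(m(x_i,r)/m_{S_i}(x_i,r)\big)$. Applying Lemma~\ref{l:balls} at the point which attains $\fm(r)$, we get
\[
\log\fm(r)-\log\fm(r-\ell/4)\le\cD(r)+C\qquad\text{for }\rho\le r\le A\rho/2.
\]
We integrate in $r$, using the monotonicity of $\fm$ and Proposition~\ref{p:zeros}(ii):
\[
\frac\ell4\,\log\frac{\fm(A\rho/4)}{\fm(\rho)}\le C\rho\,(1+\kappa\delta).
\]
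By \eqref{e:growth} the logarithm is at least $c\kappa-C$, and the claim follows.
\end{proof}

\subsection{Small pinching}
The term $1/\kappa$ in Lemma~\ref{l:large} cannot be summed over all scales. The next lemma removes it.

\begin{lemma}\label{l:small}
There is $c_0\in(0,\gamma/2)$ with the following property. If $\rho\ge4d$, $\kappa\le(\rho/d)^2\le16\kappa/\gamma$ and $\delta\kappa\le c_0$, then $\wid\{x_i\}\le Cd\sqrt\delta$.
\end{lemma}

\begin{proof}
All integrals and norms in this proof are taken on $\{y>0\}$ with respect to $y^a\d X$. Let $\kappa_i:=I(x_i,\rho)\approx\kappa$ and $\cE_i:=(X-x_i)\cdot\nabla u-\kappa_iu$. Each function $I(x_i,\cdot)$ varies by at most $\eps^2:=C\delta\kappa$ on $[\rho/A,A\rho]$.

Let $\beta d$ be the width, which we may assume positive. Define $\bc\in\R^n$ by $\bc\cdot(x_i-x_0)=\kappa_0-\kappa_i$. Then
\begin{equation}\label{e:sub}
(x_i-x_0)\cdot(\nabla_xu-\bc u)=\cE_0-\cE_i,\qquad\beta d\,|\nabla_xu-\bc u|\le2\max_i|\cE_0-\cE_i|.
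\end{equation}
We have to show that $\beta\le C\eps/\sqrt\kappa$.

\smallskip
\noindent{\bf 1.} Suppose first that $\kappa\le\bar\kappa$, where $\bar\kappa$ is the large constant required in the next steps. Normalize $x_0=0$, $\rho=1$ and $h(0,1)=1$, so that $c\le d\le1/4$. By \eqref{e:alm}, $\|\cE_i\|_{L^2(B_2\setminus B_1)}\le C\eps$. It is therefore enough to show that $\|\nabla_xu-\bc u\|_{L^2(B_2\setminus B_1)}\ge c$.

If this failed along a sequence, the vectors $\bc$ would stay bounded. Theorem~\ref{t:reg} would give a nontrivial limit with $0\in\cN(u)$ and $\nabla_xu=\bc u$ in $B_2\setminus B_1$. By analyticity, $u=e^{\bc\cdot x}\psi(y)$ in $B_2^+$. Here $(y^a\psi')'+|\bc|^2y^a\psi=0$ with zero Cauchy data, so $u\equiv0$. This is a contradiction.

\smallskip
\noindent{\bf 2.} From now on $\kappa\ge\bar\kappa$. Normalize $d=1$, so that $\rho\approx\sqrt\kappa$. For $t\in[1,4]$ consider the measure $u^2e^{-|X-x_i|^2/2t}y^a\d X$ on the annulus $\mathcal A_i:=\{\rho/A\le|X-x_i|\le A\rho\}$, normalized to have mass one. The density of $r=|X-x_i|$ with respect to $\mathrm dr/r$ is comparable to a multiple of
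\[
(r^2/t)^{\kappa_i+\bar n/2}e^{-r^2/2t},\qquad\bar n:=n+1+a.
\]
If $A$ is large, the radii outside $[8\rho/A,A\rho/8]$ have probability at most $Ce^{-c\kappa}$. For each fixed $r$, the normalized density has integral at most $C$ over $t\in[1,4]$. By \eqref{e:alm} and averaging in $t$, we can thus choose $t$ and rescale so that $d\in[1/2,1]$ and
\[
\int_{\mathcal A_i}\cE_i^2G_i\le C\eps^2H_i\quad\text{for all }i,\qquad G_i:=e^{-|X-x_i|^2/2},\quad H_i:=\int_{\mathcal A_i}u^2G_i.
\]
Relabel the points so that $H_0$ is the largest of the $H_i$, and normalize $x_0=0$, $H_0=1$. With $\xi_i:=X\cdot x_i$ we have $G_0\le e^{1/2-\xi_i}G_i$.

Let $\chi_0$ be a standard radial cutoff, equal to $1$ for $4\rho/A\le|X|\le A\rho/4$ and supported in $2\rho/A\le|X|\le A\rho/2$. Its support lies in every $\mathcal A_i$. Set
\[
v:=\chi_0\,u\sqrt{G_0},\qquad\kappa':=\kappa_0+\bar n/2,\qquad\cR v:=-y^{-a}\div(y^a\nabla v)+\big(|X|^2/4-\kappa'\big)v.
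\]
A computation gives $\cR(u\sqrt{G_0})=\cE_0\sqrt{G_0}$. The cutoff only produces radial derivatives of $u$, which are expressed by $\cE_0$ and $u$. Therefore
\[
\|\cR v\|\le\eps_1:=C\eps+Ce^{-c\kappa},\qquad\|v\|^2\ge1-\eps_1.
\]
We can make $\eps_1$ as small as we wish by the choice of $c_0$ and $\bar\kappa$.

For a smooth horizontal vector field $Y=Y(x)$, integration by parts gives
\begin{equation}\label{e:virial}
\int\cR v\,(2Y\cdot\nabla v+v\div Y)=2\int\nabla_xv\cdot DY\,\nabla_xv-\frac12\int v^2\,(\Delta\div Y+Y\cdot x).
\end{equation}
There is no contribution from $\{y=0\}$, because $gf=0$ and $g\nabla f=0$. The same identity holds for the product of $v$ with a smooth function of $x$.

\smallskip
\noindent{\bf 3.} We show that $v$ is concentrated where all the $\xi_i$ are bounded. Fix $i$, and write $\xi=\xi_i$, $\de=x_i\cdot\nabla$ and $V=\xi/2-\bc\cdot x_i$. By \eqref{e:sub} and $H_i\le1$, the function $\de v+Vv$ has norm at most $C_T$ on $\{\xi\ge-T\}$. For a cutoff $\vartheta=\vartheta(\xi)$ we expand $\int\vartheta^2(\de v+Vv)^2$ and integrate the mixed term by parts. The resulting term $2\vartheta\vartheta'Vv^2|x_i|^2$ is absorbed by $\vartheta^2V^2v^2+\vartheta'^2v^2$. Hence, whatever the size of $\bc$,
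\begin{equation}\label{e:kin}
\int_{\{|\xi|\le T\}}(\de v)^2\le C_T\qquad\forall\,T\ge1.
\end{equation}

Given $L\ge2$, take a smooth $\eta(\xi)$ equal to $-L/(L-\xi)$ for $\xi\le0$ and to $0$ for $\xi\ge1$, with $\|\eta\|_{C^3}\le C$. For $Y=\eta(\xi)x_i$, identity \eqref{e:virial} reads
\[
\frac12\int\xi\eta v^2-2\int\eta'(\de v)^2=-\frac{|x_i|^4}2\int\eta'''v^2-\int\cR v\,\big(2\eta\,\de v+|x_i|^2\eta'v\big).
\]
For $\xi\le0$ we have $\eta'=-\eta^2/L$ and $\xi\eta\ge0$. For $\xi\le-L$ we have $\xi\eta\ge L/2$. Using \eqref{e:kin} with $T=1$, we get
\[
\frac L4\int_{\{\xi\le-L\}}v^2+\frac2L\int_{\{\xi\le0\}}\eta^2(\de v)^2\le C+2\eps_1\Big(\int_{\{\xi\le0\}}\eta^2(\de v)^2\Big)^{1/2},
\]
with $C$ independent of $L$. Thus $\int_{\{\xi\le-L\}}v^2\le C/L+2\eps_1^2$. On the other side, $\int_{\{\xi\ge L\}}v^2\le e^{1/2-L}$ because $H_i\le1$. We fix $L$ large and $\eps_1$ small, so that $v^2$ has integral at least $1/2$ on $\bigcap_i\{|\xi_i|\le L\}$.

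Let $\chi_1:=\prod_i\vartheta(\xi_i/L)$, where $\vartheta$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Set $w:=\chi_1v$. By \eqref{e:kin} with $T=2L$, and since $X\cdot\nabla(\chi_0\chi_1)$ is bounded,
\begin{equation}\label{e:w}
\tfrac12\le\|w\|^2\le1,\qquad\|\cR w\|\le C,\qquad\|X\cdot\nabla w+\tfrac{\bar n}2w-Ww\|\le C,\qquad W:=\kappa'-|X|^2/2.
\end{equation}
Moreover, \eqref{e:sub} gives $\|\nabla_xw+(x/2-\bc)w\|\le C+C\eps/\beta$. The square of the left-hand side is at least $\|\nabla_xw\|^2-\frac n2\|w\|^2$. Hence
\begin{equation}\label{e:up}
\|\nabla_xw\|\le C+C\eps/\beta.
\end{equation}

\noindent{\bf 4.} It remains to show that $\|\nabla_xw\|\ge c\sqrt\kappa$. Recall that $|X|\le C\sqrt\kappa$ on the support of $w$. When we square the last inequality of \eqref{e:w}, the mixed term equals $-\int|X|^2w^2$. Therefore $\|X\cdot\nabla w\|+\|Ww\|\le C\sqrt\kappa$.

Suppose that $\|\nabla_xw\|\le\tau\sqrt\kappa$ with $\tau$ small. Then \eqref{e:virial} for $w$, with $Y=x$, gives $\|xw\|^2\le C\tau\kappa+C$. Since $|X|^2=2\kappa'-2W$, it follows that $\|yw\|^2\ge c\kappa$. Testing $\cR w$ with $y^2w$, we find
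\[
\int y^2|\nabla w|^2=\int y^2\,\frac{\kappa'+W}2\,w^2+O(\kappa)\ge c\kappa^2.
\]
On the other hand $y\de_yw=X\cdot\nabla w-x\cdot\nabla_xw$, so the same integral is at most $C\tau^2\kappa^2+C\kappa$. This is impossible for $\tau$ small and $\bar\kappa$ large. With \eqref{e:up}, we conclude that $\beta\le C\eps/\sqrt\kappa$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:flat}}
For a suitable constant $C_1$, set
\[
b_j(x):=\sum_{k=0}^j\Big(4^{k-j}\,\mathbf 1_{\{\delta_k(x)\ge c_04^{k-j}\}}+\delta_k(x)\,\mathbf 1_{\{1/C_1\le4^{k-j}I(x,r_k)\le C_1\}}\Big),
\]
\[
P(x,r):=\log\frac{I(x,r)}\lambda+\sum_{r_j\le r}\big(\delta_j(x)+b_j(x)\big).
\]
Summing first in $j$, we see that $\sum_jb_j\le C\sum_k\delta_k$. So the bound on $P$ follows from Lemma~\ref{l:sum}, and \eqref{e:P0} is clear.

A finite set with positive width is contained in a bounded dilate of a simplex of maximal volume with vertices in the set. So it suffices to prove that $\beta^2\le C\max_ib_j(x_i)$ whenever $\{x_0,\dots,x_n\}\subset E$ has diameter at most $d=r_j$ and width $\beta d$. This is trivial for $j\le1$, as then $\delta_j=1$. For $j\ge2$, let $k\le j-2$ be the largest index such that
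\[
I(x_0,r_k)\le4^{j-k}\qquad\text{or}\qquad\max_i\delta_k(x_i)\ge4^{k-j}.
\]
It exists because $\delta_0=1$. We have $\beta\le C2^{k-j}$. This is obvious if $k=j-2$, and otherwise it follows from Lemma~\ref{l:large} at the scale $r_{k+1}$.

If $\delta_k(x_i)\ge c_04^{k-j}$ for some $i$, the first term of $b_j$ gives the claim. If not, then $I(x_0,r_k)\le4^{j-k}$. Also $4^{j-k}\le16I(x_0,r_k)/\gamma$, by the maximality of $k$ when $k<j-2$ and by $I\ge\gamma$ when $k=j-2$. Lemma~\ref{l:small} yields $\beta^2\le C\max_i\delta_k(x_i)$. Since $I(x_i,r_k)\approx4^{j-k}$ for all $i$, the second term of $b_j$ gives the claim.\qed

\section{Rigidity away from the spine}\label{s:rigid}

We study a nodal point lying on the normal to an almost flat sheet of points with almost constant frequency. The exponent $p=p(n,s)\ge10$ below is fixed in the proof of Lemma~\ref{l:low}.

\begin{definition}\label{d:frame}
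Let $z\in E$ and $Q\ge2$. The points $x_0,\dots,x_{n-1}\in E$ form a \emph{$Q$-frame for $z$ at distance $\rho$} if $z-x_0=\rho\nu$, with $|\nu|=1$ and $0<\rho\le1/50$, and
\begin{itemize}
\item[(a)] $|Q\rho^{-1}(x_i-x_0)-e_i|\le1/(10n)$ for $i\geq1$, for some orthonormal vectors $e_1,\dots,e_{n-1}$;
\item[(b)] $|(x_i-x_0)\cdot\nu|\le Q^{-3/2}\rho$ for all $i$;
\item[(c)] $P(x_i,2\rho)-P(x_i,Q^{-p}\rho)\le Q^{-p}$ for all $i$.
\end{itemize}
\end{definition}

For such a frame we set $\kappa:=I(x_0,\rho)$. If $r_j\in[\rho,2\rho)$, then $\delta_j(x_i)\le Q^{-p}$ by \eqref{e:P0}. Hence Lemma~\ref{l:near} gives
\begin{equation}\label{e:kz}
I(x_i,\rho)\approx\kappa,\qquad I(z,r)\approx\kappa\quad\text{for }10\rho\le r\le40\rho.
\end{equation}

\subsection{Low frequency}

\begin{lemma}\label{l:low}
Every $Q$-frame satisfies $Q\le(2+\kappa)^C$.
\end{lemma}

\begin{proof}
Normalize $x_0=0$, $\rho=1$ and $h(0,1)=1$. Take $K\approx2+\kappa$ such that $K\ge10$ and $I(x_i,2)\le K$. Assume that $Q$ exceeds a large power of $K$. We write $O_*(\omega)$ for a quantity bounded by $K^C\omega$.

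\smallskip
\noindent{\bf 1.} We have $h(0,1+6/K)\le C$, and hence $h(x_i,1+4/K)=O_*(1)$. Theorem~\ref{t:reg} and interior estimates, on balls of radius comparable to $1/K$, show that $u$, $\nabla_xu$ and $y^a\de_yu$ have $C^\gamma$ norm $O_*(1)$ in $B^+_{1+3/K}$. The same is then true of $\cE_i:=(X-x_i)\cdot\nabla u-I(x_i,1)u$.

By (c) and \eqref{e:alm}, $\int_{B_{1+3/K}}\cE_i^2|y|^a=O_*(Q^{-p})$. Here the ball $B_{Q^{-p}}(x_i)$ is estimated by its volume. By interpolation, $\cE_i=O_*(Q^{-cp})$ in $B^+_{1+2/K}$. We fix $p\ge10$ so that $cp\ge4$.

Choose coordinates $X=(x'',x_n,y)$ such that the frame spans $\{x_n=0\}$ and $|z-e_n|\le CQ^{-1/2}$. This is possible by (a) and (b). Subtracting the $\cE_i$ as in \eqref{e:sub}, we find $\bc\in\R^{n-1}$ such that
\[
X\cdot\nabla u=\kappa u+O_*(Q^{-3}),\qquad\nabla_{x''}u=\bc u+O_*(Q^{-3})\qquad\text{in }B^+_{1+2/K}.
\]
Take $\bar X$ on the upper unit half-sphere with $|u(\bar X)|\ge c$. It shows that $\bc=O_*(1)$. If $\bc\neq0$, let $e:=\bc/|\bc|$ and $\tau:=1/(K+|\bc|)$. We can reach $(1-\tau)(\bar X+\tau e)$ from $\bar X$ by a translation followed by a dilation, or in the opposite order. Integrating the two equations along these paths gives
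\[
(1-\tau)^\kappa\,u(\bar X)\,\big(e^{\tau|\bc|}-e^{\tau(1-\tau)|\bc|}\big)=O_*(Q^{-3}).
\]
Thus $\bc=O_*(Q^{-3})$. In polar coordinates $(x_n,y)=(t\cos\theta,t\sin\theta)$ we have obtained
\begin{equation}\label{e:2d}
\nabla_{x''}u=O_*(Q^{-3}),\qquad t\de_tu-\kappa u=O_*(Q^{-3}).
\end{equation}
Moving from $\bar X$ first to $x''=0$ and then outwards to $t=1$, we get $\max_\theta|u(0,\cos\theta,\sin\theta)|\ge c$.

\smallskip
\noindent{\bf 2.} Let $\varphi(\theta)$ be the average of $u$ in the variables $(x'',t)$ against a standard mollifier of radius $1/Q$ centered at $(0,1)$. Then $\max|\varphi|\ge c$ by H\"older continuity. With $\mu:=\kappa(\kappa+a)\ge-1/4$, the equation for $u$ is
\[
\sin^{-a}\theta\,\de_\theta(\sin^a\theta\,\de_\theta u)+\mu u=-(t\de_t+\kappa+a)(t\de_t-\kappa)u-t^2\Delta_{x''}u.
\]
We move one derivative onto the mollifier and use \eqref{e:2d}. For $\psi:=\sin^a\theta\,\varphi'$ this gives
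\[
\psi'=\sin^a\theta\,\big(-\mu\varphi+O_*(Q^{-2})\big).
\]
Since $f(z)=g(z)=0$, the initial values $\varphi(0)$ and $\psi(0)$ are $O_*(Q^{-\gamma/2})$.

On $[0,1/K]$ and on $[\pi-1/K,\pi]$, Gronwall's lemma for $|\varphi|+K^{a-1}|\psi|$ loses only a constant factor. On the remaining interval we apply it to $(1+|\mu|)\varphi^2+\varphi'^2$, and we lose the factor $\exp\int C(1+|\cot\theta|)\le K^C$. Hence $\varphi=O_*(Q^{-\gamma/2})$ on $[0,\pi]$. This is a contradiction when $Q$ is a large power of $K$.
\end{proof}

\subsection{High frequency}

\begin{lemma}\label{l:high}
If $z$ has a $Q$-frame at distance $\rho$ with $\kappa\ge Q^{10}$, then $I(z,10\rho)\ge c\,Q^c\,I(z,Q^{-1/2}\rho)$.
\end{lemma}

\begin{proof}
We may assume that $Q$ is large, and we normalize $x_0=0$, $\rho=1$. At the dyadic scale in $[\rho,2\rho)$, the quantity $1+Z$ is at most $\sigma:=C\kappa Q^{-10}$ at each $x_i$.

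\smallskip
\noindent{\bf 1.} By \eqref{e:growth}, the affine function of Proposition~\ref{p:zeros}(i) at $x_i$ has slope comparable to $\kappa$. Since $m(x_i,\cdot)$ is monotone, a deviation $\omega\le\kappa$ from it at one radius persists on an interval of length $c\,\omega/\kappa$. So the deviation is at most $C\sqrt{\kappa\sigma}$ on $[1/4,4]$. Taking the maximum over $i$, we get for $1/4\le r'\le r\le4$
\begin{equation}\label{e:slope}
c\kappa(r-r')-C\kappa Q^{-5}\le\log\frac{\fm(r)}{\fm(r')}\le C\kappa(r-r')+C\kappa Q^{-5}.
\end{equation}

\noindent{\bf 2.} Let $Q^{-1/2}\le t\le Q^{-1/4}$. Consider the sets $S_i$ of Lemma~\ref{l:balls} with $d=3/Q$ and $\ell=t/Q$. By (a) and (b), a direction outside $S_i\cup(-S_i)$ is within $Ct$ of $\nu$ or of $-\nu$. So, if $S^*:=\{|e-\nu|\le Ct\}$, Proposition~\ref{p:zeros}(ii) applies to $S_i\cup S^*$. It gives a radius $r\in[1-t,1]$ such that
\[
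m_{S_i\cup S^*}(x_i,r)\ge e^{-C\sigma/t}\,m(x_i,r)\qquad\text{for all }i.
\]

In the integral \eqref{e:kernel} for $m_{S^*}(x_i,r)$, the points with $r-|w-x_i|\ge t^2$ contribute at most $C\,m(x_i,r-\ell/4)$, because $\ell\le t^2$. The other points lie in $B'_{t'}(z)$, where $t':=Ct\geq t$. With Lemma~\ref{l:balls}, this yields
\[
e^{-C\sigma/t}\,\fm(r)\le C\,\fm(r-\ell/4)+C\int_{B'_{t'}(z)}(f+g).
\]
By \eqref{e:slope}, the first term on the right is at most half of the left-hand side.

Conversely, for a fixed $L>1$, formula \eqref{e:kernel} gives $\int_{B'_{Lt'}(z)}(f+g)\le Ct^{-C}\,\fm(1+2Lt')$. Using \eqref{e:slope} again, we conclude that $\bar m(z,Lt')\le e^{C_L\kappa t}\,\bar m(z,t')$. By \eqref{e:mbar},
\[
I(z,t')\log L-C\,I(z,2Lt')\le C_L\,\kappa\,Q^{-1/4}.
\]
We fix $L$ large. Then either $I(z,2Lt')\ge2I(z,t')$ or $I(z,t')\le C\kappa Q^{-1/4}$.

Apply this to all the values $t=(2L)^kQ^{-1/2}\le Q^{-1/4}$ with $k\geq0$. If the first alternative always holds, the frequency at $z$ doubles at least $c\log Q$ times. If the second holds once, we conclude by \eqref{e:kz}.
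\end{proof}

\begin{proposition}\label{p:rigid}
For every sufficiently large $C_2$ there is $C_3>C_2$ with the following property. Let $z\in E$, $\varrho\le1/100$ and $D\ge1$ satisfy
\[
P(z,20\varrho)-P(z,e^{-C_2D}\varrho)\le D.
\]
Then for $Q=e^{C_2D}$ or for $Q=e^{C_3D}$, the point $z$ has no $Q$-frame at a distance in $[\varrho/2,2\varrho]$.
\end{proposition}

\begin{proof}
Suppose that both frames exist. By \eqref{e:kz} their values of $\kappa$ are comparable. If $C_3$ is large, Lemma~\ref{l:low} for the second frame shows that the first has $\kappa\ge e^{10C_2D}$. Lemma~\ref{l:high} and \eqref{e:P0} then give $D\ge c\,C_2D-C$, which is false for large $C_2$.
\end{proof}

\section{The measure of the free boundary}\label{s:measure}

\subsection{A packing lemma}
We recall the discrete Reifenberg theorem \cite[Definition~3.1 and Theorem~3.4]{NV1}. It is important for us that no flatness is required on balls of small mass.

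\begin{theorem}[Naber--Valtorta]\label{t:NV}
There are dimensional constants $\eps_0,\delta_*,C_0>0$ such that the following holds. Let $B'_{t_w}(w)\subset B_2'$ be disjoint balls and $\mu:=\sum_wt_w^{n-1}\delta_w$. Set
\[
\beta_\mu^2(x,t):=\inf_{V}\,t^{-n-1}\int_{B'_t(x)}\operatorname{dist}(\cdot,V)^2\d\mu\quad\text{if }\mu(B'_t(x))\ge\eps_0t^{n-1},\qquad\beta_\mu(x,t):=0\quad\text{otherwise},
\]
where $V$ ranges over the affine hyperplanes of $\R^n$. If
\[
\int_{B'_r(x')}\int_0^r\beta^2_\mu(x,t)\,\frac{\mathrm dt}t\d\mu(x)\le\delta_*r^{n-1}\qquad\text{for all }B_r'(x')\subset B_2',
\]
then $\mu(B_1')\le C_0$.
\end{theorem}

To count holes, we need balls whose centers do not belong to $E$. Given $R\le1$, $\eta\in(0,1)$ and $T\ge1$, we call $B_t'(w)$ \emph{$T$-admissible} if $w=\sum_{i=0}^{n-1}\lambda_ix_i$, where $\sum\lambda_i=1$, $\sum|\lambda_i|\le T$, and the \emph{generators} $x_i\in E$ satisfy
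\[
|x_i-w|\le Tt,\qquad P(x_i,R)-P(x_i,\min\{Tt,R\})\le\eta.
\]

\begin{lemma}\label{l:pack}
If $\eta\le\eta(T)$, then every finite disjoint family of $T$-admissible balls $B'_{t_w}(w)$ contained in a ball of radius $100R$ satisfies $\sum_wt_w^{n-1}\le C(T)R^{n-1}$.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $T$. Let $R':=R/(100T)$. After discarding a bounded number of balls and splitting the family, we may assume that the radii and the mutual distances of the centers are less than $R'$. We prove that
\[
\mu(B'_r(v))\le C_0r^{n-1}\qquad\text{for all centers $v$ and all }t_v\le r\le R'.
\]
The claim is vacuous for small $r$, so by induction we may assume it for radii up to $r/2$. By covering, and by disjointness for the balls of large radius, we then have
\begin{equation}\label{e:rough}
\mu\big(\{w\in B'_t(x):t_w\le t\}\big)\le Ct^{n-1}\qquad\forall\,x\in\R^n,\ t\le4r.
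\end{equation}
We keep only the centers in $B_r'(v)$. Their balls lie in $B'_{2r}(v)$.

For $t\le2r$, let $j$ be defined by $4Tt\le r_j<8Tt$. For a center $w$ with generators $x_i$, set
\[
\omega(w,t):=\sum_i\big(P(x_i,r_j)-P(x_i,r_{j+1})\big)+\eta\,\mathbf 1_{\{t_w\ge c_1t\}}\quad\text{if }t\ge t_w,\qquad\omega(w,t):=0\quad\text{otherwise}.
\]
The small constant $c_1$ is chosen below. By admissibility, $\int_0^{2r}\omega(w,t)\,\mathrm dt/t\le C\eta$. We claim that, for every center $x$,
\begin{equation}\label{e:beta}
\beta_\mu^2(x,t)\le C\,t^{1-n}\int_{B'_t(x)}\omega(w,t)\d\mu(w).
\end{equation}

We may assume that $\beta_\mu(x,t)>0$. Then $B'_t(x)$ contains at least two centers, so all the centers in it have $t_w\le t$. We apply \eqref{e:P1} to their generators. It follows that any set of these centers has width at most $Ct\max\omega(\cdot,t)^{1/2}$, the maximum being taken over the set. If one center has $t_w\ge c_1t$, then \eqref{e:beta} follows from $\beta_\mu^2\le C\eta$.

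Otherwise, by \eqref{e:rough}, the $c_1t$-neighborhood of an $(n-2)$-plane has mass at most $Cc_1t^{n-1}$ in $B'_t(x)$. For $c_1$ small this is at most half of the mass of the ball. Let $\sigma_1\ge\dots\ge\sigma_n$ be the eigenvalues of the covariance matrix of the normalized restriction of $\mu$ to the ball. Then $\sigma_{n-1}\ge ct^2$. The product $\sigma_1\cdots\sigma_n$ is a dimensional multiple of the mean squared volume of the simplex spanned by $n+1$ independent centers. So it is at most $Ct^{2n}$ times the mean of $\omega(\cdot,t)$. This bounds $\sigma_n$ and proves \eqref{e:beta}.

We integrate \eqref{e:beta}, apply Fubini's theorem and use \eqref{e:rough} twice. For every $B'_{r'}(x')\subset B'_{2r}(v)$ we obtain
\[
\int_{B'_{r'}(x')}\int_0^{r'}\beta_\mu^2\,\frac{\mathrm dt}t\d\mu\le C\int_{B'_{2r'}(x')}\int_0^{r'}\omega\,\frac{\mathrm dt}t\d\mu\le C\eta\,(r')^{n-1}.
\]
For $\eta$ small, Theorem~\ref{t:NV} completes the induction.
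\end{proof}

\subsection{The covering argument}
Fix $r_*\in(0,1)$. Let $\cF(M)$ be the supremum of $\#S\cdot(r_*/R)^{n-1}$ over all $R\in[r_*,1]$ and all $r_*$-separated sets $S\subset E$ such that $\diam S\le R$ and $P(\cdot,R)\le M$ on $S$. Then $\cF(M)$ is finite, and it vanishes for $M<0$.

\begin{proposition}\label{p:cover}
There is $\alpha_0=\alpha_0(n,s)$ such that $1+\cF(M)\le e^{\alpha_0(M+1)}$ for all $M\ge-1$.
\end{proposition}

\begin{proof}
We shall find $\eta=\eta(n,s)\in(0,1)$ such that, for $M\geq0$,
\begin{equation}\label{e:rec}
1+\cF(M)\le\sum_{1\le D\le M+1}e^{CD}\Big(1+\cF\big(M-\max\{\eta,D-1\}\big)\Big),
\end{equation}
where $D$ runs over integers. The proposition follows by induction on $\lfloor M/\eta\rfloor$, once $\alpha_0$ is so large that $\sum_{D\ge1}e^{CD-\alpha_0\max\{\eta,D-1\}}\le1$.

We choose a small $\theta$ in step 1 and $T=T(\theta)$ in step 2, and we then take $\eta\le\min\{\eta(1),\eta(T)\}$. Let $S$ and $R$ be as in the definition of $\cF(M)$. We say that $x\in S$ is \emph{alive} at scale $r$ if $P(x,r)\ge M-\eta$. At most $\cF(M-\eta)(R/r_*)^{n-1}$ points are not alive at scale $R$, and we remove them. For the remaining points, let $r_x$ be the least scale in $[r_*,R]$ at which $x$ is alive.

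\smallskip
\noindent{\bf 1.} Call $x$ \emph{degenerate} if, for some $t_x\in[r_x,R]$, the points of $B'_{3t_x}(x)$ alive at scale $t_x$ lie within $\theta t_x$ of an $(n-2)$-plane. Select a maximal disjoint family among the balls $B'_{t_x}(x)$, in order of decreasing radius. These balls are $1$-admissible, so $\sum t_x^{n-1}\le CR^{n-1}$, with $C$ independent of $\theta$.

Every degenerate point lies in $B'_{2t_x}(x)$, and is alive at scale $t_x$, for some selected $x$. The points attached to one $x$ can be split into $C\theta^{2-n}$ sets of diameter at most $\theta t_x$. Each of these sets has at most $1+\cF(M)(\theta t_x/r_*)^{n-1}$ elements. Hence the number of degenerate points is at most
\[
\big(C\theta\,\cF(M)+C\theta^{2-n}\big)(R/r_*)^{n-1}.
\]
We fix $\theta$ so that $C\theta\le1/2$.

\smallskip
\noindent{\bf 2.} Let $S'$ be the set of the other points, which we may assume nonempty. If $x\in S'$ and $r_x\le r\le R$, we can choose $n$ points of $B'_{3r}(x)$, alive at scale $r$, as follows. The first is $x$, and each further one is at distance at least $\theta r$ from the affine hull of the previous ones. Let $V(x,r)$ be the hyperplane through them. Define
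\[
\varrho(w):=\min_{x\in S'}\big(|w-x|+r_x\big).
\]
This function is $1$-Lipschitz, $\varrho\ge r_*$, and $\varrho(x)\le r_x$ on $S'$. If $x$ attains the minimum for some $w$, then $\varrho(x)=r_x$ by the triangle inequality.

A point $w$ within distance $R$ of $S'$ is a \emph{core point} if $B'_{\varrho(w)/10}(w)$ is $T$-admissible. We fix $T$ so large that the following are core points:
\begin{itemize}
\item every $x\in S'$ which attains the minimum defining $\varrho(w)$ for some $w$;
\item every $w\in V(x,r)$ with $|w-x|=r$ and $\varrho(w)\ge r/(100n)$.
\end{itemize}
Let $\mathcal C$ be a maximal set of core points whose balls $B'_{\varrho(w)/10}(w)$ are disjoint. By Lemma~\ref{l:pack},
\begin{equation}\label{e:core}
\sum_{w\in\mathcal C}\varrho(w)^{n-1}\le CR^{n-1}.
\end{equation}
Note that if the balls $B'_{\varrho(w)/10}(w)$ and $B'_{\varrho(w')/10}(w')$ meet, then $|w-w'|<\min\{\varrho(w),\varrho(w')\}/4$.

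\smallskip
\noindent{\bf 3.} Let $C_2,C_3$ be as in Proposition~\ref{p:rigid}, with $C_2$ large. For $z\in S'$ let $D(z)$ be the least integer $D\ge1$ such that
\[
P(z,R)-P\big(z,e^{-C_2D}\varrho(z)\big)\le D.
\]
Then $D(z)\le M+1$. Let $S_D:=\{z\in S':D(z)=D\}$, and let $Y_D\subset S_D$ be a maximal set whose balls $B'_{\varrho(z)/10}(z)$ are disjoint. In steps 4 and 5 we show that
\begin{equation}\label{e:YD}
\sum_{z\in Y_D}\varrho(z)^{n-1}\le e^{CD}R^{n-1}.
\end{equation}

Let us first deduce \eqref{e:rec}. The balls $B'_{\varrho(z)/4}(z)$ with $z\in Y_D$ cover $S_D$. Cut each of them into at most $e^{CD}$ pieces of diameter at most $R':=e^{-C_2D}\varrho(z)/2$. If $R'<r_*$, a piece contains at most one point of $S_D$.

If $R'\ge r_*$, let $z'\in S_D$ belong to the piece. Then $r_{z'}\ge\varrho(z')>R'$, so $P(z',R')<M-\eta$. Moreover $P(z',R')\le M-(D-1)$, by the minimality of $D(z')$. Therefore
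\[
\#S_D\le e^{CD}\Big(1+\cF\big(M-\max\{\eta,D-1\}\big)\Big)(R/r_*)^{n-1}.
\]
We sum over $D$, add the removed and the degenerate points, and absorb $\cF(M)/2$. This gives \eqref{e:rec}.

\smallskip
\noindent{\bf 4.} Only a bounded number of points of $Y_D$ have $\varrho(z)>R/100$. To each of the others we apply Proposition~\ref{p:rigid} with $\varrho=\varrho(z)$. Treating the two values of $Q$ separately, we may assume that, for a fixed $Q\in\{e^{C_2D},e^{C_3D}\}$, no $z$ has a $Q$-frame at a distance in $[\varrho(z)/2,2\varrho(z)]$. Set $\eps:=Q^{-p}/4$. We claim that each $z$ satisfies one of the following conditions.
\begin{itemize}
\item[(I)] There is a core point $w$ with $|w-z|\le3\varrho(z)$ and $\varrho(w)\ge\eps\varrho(z)$.
\item[(II)] There is $x_z\in S'$ with $|x_z-z|\le3\varrho(z)$ and $r_{x_z}\le\eps\varrho(z)$, such that every $x\in S'$ with $|x-x_z|\le2\eps\varrho(z)$ satisfies $P(x,4\varrho(z))-P(x,\eps\varrho(z))>Q^{-p}$.
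\end{itemize}

Assume this for the moment. In case (I) we can attach $z$ to some $w\in\mathcal C$ with $|w-z|\le4\varrho(z)$ and $\eps\varrho(z)/2\le\varrho(w)\le5\varrho(z)$. By a comparison of volumes, the points attached to one $w$ satisfy $\sum\varrho(z)^{n-1}\le C\eps^{-n}\varrho(w)^{n-1}$. With \eqref{e:core}, this gives the bound \eqref{e:YD} for the points in case (I).

In case (II) the balls $B_z:=B'_{\eps\varrho(z)}(x_z)$ are $1$-admissible. Suppose that $B_z$ meets $B_{z'}$ and that $\varrho(z')\ge\varrho(z)$. Then $P(x_z,\cdot)$ increases by more than $Q^{-p}$ on $[\eps\varrho(z'),4\varrho(z')]$. Its total increase on $[\eps\varrho(z),R]$ is at most $1$. So $\varrho(z')$ lies in one of at most $CQ^p\log Q$ dyadic intervals. Each such interval accounts for a bounded number of points $z'\in Y_D$, because $|z'-x_z|\le4\varrho(z')$.

Coloring the balls $B_z$ in order of decreasing radius, we therefore split them into $CQ^p\log Q$ disjoint families. Lemma~\ref{l:pack} gives $\sum(\eps\varrho(z))^{n-1}\le CQ^p\log Q\cdot R^{n-1}$. This completes the proof of \eqref{e:YD}.

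\smallskip
\noindent{\bf 5.} It remains to prove the claim. Suppose that $z$ satisfies neither (I) nor (II). We construct a $Q$-frame. Write $\varrho=\varrho(z)$ and $d:=\varrho/Q$.

Let $x\in S'$ satisfy $\varrho=|z-x|+r_x$. It is a core point, so $r_x<\eps\varrho$. Let $e_1,\dots,e_{n-1}$ be an orthonormal basis of $V(x,d)-x$, and set $w_i^\pm:=x\pm de_i$. Since (I) fails, $\varrho(w_i^\pm)<d/(100n)$. A point $x_i^\pm\in S'$ attaining $\varrho(w_i^\pm)$ is within $d/(100n)$ of $w_i^\pm$. It is a core point, so $r_{x_i^\pm}<\eps\varrho$.

Since (II) fails, there are points $\tilde x_0,\tilde x_i^\pm\in S'$, within $2\eps\varrho$ of $x$ and $x_i^\pm$ respectively, at which
\[
P(\cdot,4\varrho)-P(\cdot,\eps\varrho)\le Q^{-p}.
\]
Write $z-\tilde x_0=\rho\nu$ with $|\nu|=1$. Then $|\rho-\varrho|\le3\eps\varrho$, and the points $\tilde x_0,\tilde x_1^+,\dots,\tilde x_{n-1}^+$ satisfy (a) and (c) of Definition~\ref{d:frame}.

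To check (b), let $v_i^\pm:=(\tilde x_i^\pm-\tilde x_0)/d$. These vectors are within $1/(50n)$ of $\pm e_i$. The definition of $\varrho(z)$ gives $|z-\tilde x_i^\pm|\ge\varrho-3\eps\varrho$. Squaring this inequality, we get $v_i^\pm\cdot\nu\le C/Q$.

By \eqref{e:P1} at the dyadic scale in $[3d,6d)$, all the $v_i^\pm$ lie within $C/Q$ of a linear hyperplane $V$. Let $\nu'$ be the projection of $\nu$ on $V$. Since $V$ is close to the span of the $e_i$, one of the vectors satisfies $v_i^\pm\cdot\nu'\ge c|\nu'|$. Hence $|\nu'|\le C/Q$, and so $|v_i^+\cdot\nu|\le C/Q$ for all $i$. For $C_2$ large this implies (b). We have built a $Q$-frame for $z$, contrary to the choice of $Q$.
\end{proof}

\subsection{Proof of the main results}\label{ss:end}

\begin{proof}[Proof of Theorems~\ref{t:main} and \ref{t:mult}]
Since $\cN(u)=\cN_\gamma(u)$, it suffices to prove the estimate of Theorem~\ref{t:mult} for every $\lambda\ge\gamma$. By Lemma~\ref{l:near}, $I(x,1/16)\le CN$ on $B'_{1/2}$. In particular, the set to be estimated is empty unless $\lambda\le CN$.

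Cover $B'_{1/2}$ by a bounded number of small balls and rescale each of them. This reduces us to \eqref{e:stand}, with $CN$ in place of $N$. Propositions~\ref{p:flat} and \ref{p:cover}, with $R=1$, show that an $r_*$-separated subset of $E$ has at most
\[
e^{C\alpha_0(1+\log(CN/\lambda))}\,r_*^{1-n}\le C\,(N/\lambda)^\alpha\,r_*^{1-n}
\]
points. The balls of radius $2r_*$ centered on a maximal such subset cover $\cT_{r_*}(E)$. This gives the volume estimate for small radii. For radii bounded from below the estimate is trivial. The same covering gives the bound on the Hausdorff measure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:poly}]
Let $u$ be the even extension of $v$ minus the polynomial $\tilde\varphi$ of \eqref{e:ext}. It solves \eqref{e:pb} in every ball, and $\Gamma(u)=\de\{v=\varphi\}$. We may assume that $u\not\equiv0$. Since $u$ grows at most like $|X|^d$, the monotonicity of the frequency gives $I(x,r)\le d$ for all $x$ and $r$. We conclude by applying Theorem~\ref{t:main} to $u(x+2R\,\cdot)$.
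\end{proof}

\end{document}
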